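\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\actson}{\curvearrowright}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{Id}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Entropy, Amenable Couplings and Uniqueness of Cartan Subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive rigidity of group measure space von Neumann algebras from entropy. Let $\Gamma\actson(X,\mu)$ be a free, ergodic, probability measure-preserving action of an arbitrary countable nonamenable group, and suppose that it has infinite sofic or Rokhlin entropy. We show that any free ergodic action with an isomorphic crossed product is orbit equivalent to it up to amenable kernels, in a precise sense. In particular, the crossed product determines the bounded cohomology of the orbit equivalence relation. We also show that $L^{\infty}(X)$ is the unique Cartan subalgebra, up to unitary conjugacy, whenever $\Gamma$ has nonzero bounded cohomology with mixing coefficients in some degree, or is a discrete Zariski dense subgroup of a semisimple Lie group. We assume neither an approximation property for the group nor a product structure for the action. These are replaced by the theorem of Hayes and Seward on the Koopman representation relative to the Outer Pinsker factor.
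\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to show that the entropy of an action of a nonamenable group constrains the Cartan subalgebras of its crossed product. Entropy for actions of sofic groups was introduced by Bowen \cite{Bow}. Seward \cite{SewKrieger} defined Rokhlin entropy for all countable groups, and it is an upper bound for sofic entropy. Hayes \cite{HayesPolish,Hayes} discovered that sofic entropy controls the Koopman representation. If $Z$ is the Outer Pinsker factor of $\Gamma\actson(X,\mu)$, then $L^{2}(X)\ominus L^{2}(Z)$ embeds into $L^{2}(Z,\ell^{2}(\Gamma))^{\oplus\infty}$ as a representation of $L^{\infty}(Z)\rtimes_{\textnormal{alg}}\Gamma$. Hence $X\to Z$ is mixing, and has spectral gap if $\Gamma$ is nonamenable. Seward \cite{SewKoop} proved the same for Rokhlin entropy.

Mixing and spectral gap are basic ingredients of Popa's deformation/rigidity theory, and rigidity of von Neumann algebras is one of the motivations given in \cite{Hayes}. A central problem there is to decide when $L^{\infty}(X)$ is the only Cartan subalgebra of $L^{\infty}(X)\rtimes\Gamma$ up to unitary conjugacy. When it is, the crossed product determines the action up to orbit equivalence. Uniqueness can fail \cite{CJ,OP2}, and two actions with isomorphic crossed products need not even have measure equivalent groups \cite{CI}.

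The uniqueness theorems in the literature assume a good deal about the group or about the action. Popa and Vaes \cite{PV1,PV2}, building on \cite{OP}, treat all actions of free and hyperbolic groups by using weak amenability, and Ioana \cite{IoanaAFP} extends this to many amalgamated free products. Boutonnet, Ioana and Peterson \cite{BIP} dispense with weak amenability for properly proximal groups, but only for weakly compact Cartan subalgebras. Very recently Zhao \cite{Zhao} proved Popa's conjecture that Bernoulli shifts of all nonamenable groups have a unique Cartan subalgebra. That proof uses the independent coordinates of the shift throughout. Since the weak Pinsker property fails for nonamenable groups \cite{BowWP,ABS}, there is no splitting theorem which would supply such coordinates for a general action.

Our hypothesis on the action concerns only its entropy. We identify factors with invariant sigma-algebras, and write $h(X|Z)$ for the Rokhlin entropy of $X$ relative to a factor $Z$.

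\begin{definition}
A free, ergodic, probability measure-preserving action $\Gamma\actson(X,\mu)$ has \emph{positive entropy at infinity} if there are factors $Z_{1}\subseteq Z_{2}\subseteq\cdots$ which together generate $X$ and satisfy $h(X|Z_{n})>0$ for all $n$.
\end{definition}

Every action of infinite Rokhlin entropy has this property: take each $Z_{n}$ to be generated by a finite partition and use subadditivity. By \cite{SewKrieger}, these are exactly the free ergodic actions \emph{with no finite generating partition}. They include all free ergodic actions of infinite sofic entropy.

To state the result we need a weakening of orbit equivalence.

\begin{definition}
A \emph{coupling} of probability measure-preserving actions $\Gamma\actson(X,\mu)$ and $\Lambda\actson(Y,\nu)$ is a $\Gamma\times\Lambda$-quasi-invariant probability measure $\eta$ on $X\times Y$ with marginals $\mu,\nu$, so that
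\[L^{\infty}(X\times Y,\eta)^{\Lambda}=L^{\infty}(X),\qquad L^{\infty}(X\times Y,\eta)^{\Gamma}=L^{\infty}(Y).\]
It is \emph{amenable} if each of $\Gamma$ and $\Lambda$ acts amenably on $(X\times Y,\eta)$ in the sense of Zimmer. It is \emph{recurrent} if $\{g\in\Gamma:\eta(gE\cap E)>0\}$ is infinite whenever $\eta(E)>0$.
\end{definition}

The graph of an orbit equivalence and its translates carry a coupling on which each group has a fundamental domain. It is amenable and not recurrent. Next let $N\triangleleft\Gamma$, let $Y$ be the space of $N$-ergodic components of $X$, and suppose that $\Lambda=\Gamma/N$ acts freely on $Y$. The graph of $X\to Y$ again gives a coupling. It is amenable exactly when $N$ is amenable, and recurrent exactly when $N$ is infinite. So we regard an amenable coupling as an orbit equivalence up to amenable kernels.

\begin{theorem}\label{T:main}
Let $\Gamma$ be a countable, discrete, nonamenable group. Let $\Gamma\actson(X,\mu)$ be a free, ergodic, probability measure-preserving action with positive entropy at infinity, for instance one with infinite sofic or Rokhlin entropy. Set $M=L^{\infty}(X)\rtimes\Gamma$.

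(i): If $\Lambda\actson(Y,\nu)$ is any free, ergodic, probability measure-preserving action with $L^{\infty}(Y)\rtimes\Lambda\cong M$, then the two actions have an amenable coupling.

(ii): If $M$ has a Cartan subalgebra which is not unitarily conjugate to $L^{\infty}(X)$, then $\Gamma\actson(X,\mu)$ has a recurrent amenable coupling with itself.
\end{theorem}

Bounded cohomology does not see amenable kernels. So (i) gives an invariant of the von Neumann algebra, with no further condition on either group.

\begin{cor}\label{C:cohomology}
In the situation of Theorem \ref{T:main} (i), we have
\[H_{b}^{n}(\Gamma,L^{\infty}(X))\cong H_{b}^{n}(\Lambda,L^{\infty}(Y))\quad\mbox{for all $n\geq 0$.}\]
\end{cor}

A recurrent amenable coupling behaves like an infinite amenable normal subgroup, and many groups have none.

\begin{cor}\label{C:Cartan}
Suppose that a countable nonamenable group $\Gamma$ satisfies one of the following conditions.

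(a): $H^{n}_{b}(\Gamma,\mathcal H)\ne0$ for some $n$ and some separable, mixing, unitary representation $\mathcal H$.

(b): $\Gamma$ is a discrete, Zariski dense subgroup of a connected, semisimple Lie group with trivial center and no compact factors.

Then for every free ergodic action $\Gamma\actson(X,\mu)$ with positive entropy at infinity, $L^{\infty}(X)$ is the unique Cartan subalgebra of $L^{\infty}(X)\rtimes\Gamma$ up to unitary conjugacy.
\end{cor}

The degree in (a) is arbitrary. Already $n=2$ covers all acylindrically hyperbolic groups \cite{HO}. In (b) there is no condition on the rank or the covolume. For all of these groups, a free ergodic action whose crossed product has a second Cartan subalgebra must have a finite generating partition.

Let us describe the proof. Put $A=L^{\infty}(X)$ and let $D$ be another Cartan subalgebra. We study the joint spectral measure $\sigma$ of $A$ and $D$ on $L^{2}(M)$, and the joint spectral measure $\Sigma$ of the two actions of $A$ on $L^{2}(M)\otimes_{D}L^{2}(M)$. Our main new tool is a dichotomy (Lemma \ref{L:position} and Proposition \ref{P:amenable}). Either such a measure is absolutely continuous relative to a large Outer Pinsker factor, or the Hayes--Seward embedding turns its densities into Reiter functions and the coupling is amenable. We then exclude the first alternative, for $\sigma$ and for $\Sigma$.

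This second half owes much to \cite{Zhao}. From there we take the two measures, the argument for Lemma \ref{L:commutant}, and the idea of a compression estimate for one Bernoulli coordinate, proved by revealing that coordinate in small independent steps. We also take the plan of using the estimate twice, once to pass from $\Sigma$ to $\sigma$ and once to reach a contradiction. Working over a factor, we need an estimate which tolerates arbitrary weights, and we prove one in the appendix. Zhao's appeal to weak compactness is replaced by a spectral gap argument in a standard form, in the spirit of \cite{OP,PV1}.

We do not obtain uniqueness of the Cartan subalgebra for every nonamenable group, so our results do not contain Zhao's theorem. Nor do we treat all actions of finite positive entropy. See Question \ref{Q}.

\section{Proof of the Main Theorem}

Throughout this section $\Gamma\actson(X,\mu)$ is as in Theorem \ref{T:main}, $A=L^{\infty}(X)$, and $\tau$ is the trace on $M=A\rtimes\Gamma$. For a factor $Z$ we set $M_{Z}=L^{\infty}(Z)\rtimes\Gamma\subseteq M$. We write $\EE_{Z}\colon M\to M_{Z}$ for the trace-preserving conditional expectation, and $(\mu_{z})_{z\in Z}$ for the disintegration of $\mu$. For a subalgebra $B\subseteq M$, the expectation onto $B$ is $\EE_{B}$. The norm of a measure is its total variation norm.

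A nonsingular action $\Gamma\actson(\Omega,\eta)$ is amenable if and only if it has \emph{Reiter functions} (see \cite[Chapter 3]{ADR}). These are measurable maps $m_{n}\colon\Omega\to\Prob(\Gamma)$ so that
\[\|g\,m_{n}(g^{-1}\omega)-m_{n}(\omega)\|_{1}\to0\quad\mbox{in measure, for all $g\in\Gamma$.}\]

For a family $\mathcal F$ of measurable sets, the outer Rokhlin entropy $h(\mathcal F|Z)$ is the infimum of $H(\alpha|Z)$ over the countable partitions $\alpha$ of $X$ whose translates, together with $Z$, generate a sigma-algebra containing $\mathcal F$. It is countably subadditive \cite{AS}. We use the following facts about our free ergodic action.
\begin{enumerate}[(E1)]
\item There are free factors of arbitrarily small outer entropy (\cite{ST}, see \cite[Lemma 2.2]{SewSinai}).
\item If $h(X|W)>0$, then $X$ has a nontrivial Bernoulli factor which is independent of $W$. This is the relative Sina\u{\i} theorem of \cite{SewSinai}. Since $\Gamma$ is nonamenable, every nontrivial Bernoulli shift factors onto every other one \cite{BowGL}, so the base may be chosen freely.
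\item If a subrepresentation of $L^{\infty}(Z)\rtimes_{\textnormal{alg}}\Gamma$ on $L^{2}(X)$ is singular with respect to $L^{2}(Z,\ell^{2}(\Gamma))$, then the sigma-algebra $\mathcal F$ it generates has $h(\mathcal F|Z)=0$. This is \cite[Theorem 4.1]{SewKoop}, the Rokhlin entropy version of the main theorem of \cite{Hayes}.
\end{enumerate}

\begin{lemma}\label{L:tower}
There are factors $Z_{1}\subseteq Z_{2}\subseteq\cdots$ which generate $X$, and factors $W_{n}\supseteq Z_{n}$, with the following properties.

(i): $L^{2}(X)\ominus L^{2}(Z_{n})$ embeds into $L^{2}(Z_{n},\ell^{2}(\Gamma))^{\oplus\infty}$ as a representation of $L^{\infty}(Z_{n})\rtimes_{\textnormal{alg}}\Gamma$.

(ii): $M_{W_{n}}'\cap M=\CC$, and there is a standard Gaussian random variable on $X$ whose $\Gamma$-translates are independent, and jointly independent of $W_{n}$.
\end{lemma}

\begin{proof}
Let $Z_{n}^{0}$ be factors witnessing positive entropy at infinity. Let $Z_{n}$ be the Outer Pinsker factor relative to $Z_{n}^{0}$, which consists of all sets $E$ with $h(\{E\}|Z_{n}^{0})=0$. These factors increase. By subadditivity $h(X|Z_{n})>0$, and $Z_{n}$ contains every $\mathcal F$ with $h(\mathcal F|Z_{n})=0$. By (E3), $L^{2}(X)\ominus L^{2}(Z_{n})$ has no nonzero singular subrepresentation, which gives (i).

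By (E1) and subadditivity, there is a free factor $W_{n}\supseteq Z_{n}$ with $h(X|W_{n})>0$. Freeness gives $L^{\infty}(W_{n})'\cap M=A$, so $M_{W_{n}}'\cap M=\CC$ by ergodicity. The rest of (ii) is (E2).
\end{proof}

We fix these factors. We may discard finitely many terms of the sequences whenever convenient.

Let $D=L^{\infty}(Y,\nu)$ be a Cartan subalgebra of $M$ which is \emph{not} unitarily conjugate to $A$. By Popa's criteria (\cite[Theorem A.1]{PopaBetti} and \cite[Section 2]{PopaSR}), there are unitaries $d_{k}\in D$ with
\begin{equation}\label{E:Popa}
\|\EE_{A}(xd_{k}y)\|_{2}\to0\quad\mbox{for all $x,y\in M$.}
\end{equation}
Fix a countable group $\mathcal G$ of unitaries which normalize $D$ and generate $M$. It acts on $(Y,\nu)$, preserving the measure.

We use the two $M$-$M$ bimodules $L^{2}(M)$ and $L^{2}(M)\otimes_{D}L^{2}(M)$. The vectors $1$ and $1\otimes1$ have joint spectral measures $\sigma^{0}$ on $X\times Y$ and $\Sigma^{0}$ on $X\times X$, given by
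\[\sigma^{0}(f\otimes d)=\tau(fd),\qquad\Sigma^{0}(f\otimes f')=\tau(\EE_{D}(f)\EE_{D}(f')).\]
Choose $c_{g}>0$ with $\sum_{g\in\Gamma}c_{g}=1$, and set
\[\sigma=\sum_{g}c_{g}\,(g,e)\sigma^{0},\qquad\Sigma=\sum_{g,h}c_{g}c_{h}\,(g,h)\Sigma^{0}.\]
The marginals of $\sigma$ are $\mu$ and $\nu$. The measure $\Sigma$ is symmetric with marginals $\mu$.

The vectors $fu_{g}$ are total in $L^{2}(M)$. Hence the left action of $A$ and the right action of $D$ generate a copy of $L^{\infty}(\sigma)$. Likewise, the two actions of $A$ on $L^{2}(M)\otimes_{D}L^{2}(M)$ generate a copy of $L^{\infty}(\Sigma)$. Normalizing unitaries implement the actions on the two coordinates. In particular, $\sigma$ is quasi-invariant under $\Gamma\times\mathcal G$.

To treat both cases at once, we let $(\mathcal K,C,T,\eta)$ stand for either of
\[(L^{2}(M),D,Y,\sigma),\qquad(L^{2}(M)\otimes_{D}L^{2}(M),A,X,\Sigma).\]
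Thus $C=L^{\infty}(T)$ acts on the right of $\mathcal K$. Unless we say otherwise, $\Gamma$ acts on $X\times T$ through the first coordinate. We call $\mathcal G$, respectively the copy of $\Gamma$ acting on $T$, the \emph{second group}. The next lemma follows \cite[Lemma 2.4]{Zhao}.

\begin{lemma}\label{L:commutant}
Suppose that $S$ lies in the von Neumann algebra generated by the two actions of $M$ on $\mathcal K$, and commutes with the right action. Then $S$ is left multiplication by an element of $M$.
\end{lemma}

\begin{proof}
This is clear for $L^{2}(M)$, so consider the other case. The operators $1\otimes d$ for $d\in D$, and the unitaries $x\otimes y\mapsto xv^{*}\otimes vy$ for $v\in\mathcal G$, commute with both actions of $M$ and hence with $S$.

Since $D$ is maximal abelian, its left action and the right action of $M$ generate $D'\subseteq B(L^{2}(M))$. The representation $x\mapsto1\otimes_{D}x$ of $D'$ is normal. So $S$ commutes with $1\otimes_{D}e_{D}$, which is the projection onto $L^{2}(M)\otimes1$.

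The restriction of $S$ to this subspace commutes with $x\otimes1\mapsto(xv^{*}\otimes v)v^{*}=xv^{*}\otimes1$ for all $v\in\mathcal G$. So the restriction is left multiplication by an element of $M$. Finally, $L^{2}(M)\otimes1$ generates $\mathcal K$ as a right module.
\end{proof}

It follows that a function in $L^{\infty}(\eta)$ which is invariant under the second group lies in $A'\cap M=A$. By symmetry, a $\Gamma$-invariant function lies in $C$. In particular, $\Sigma$ is a coupling of $\Gamma\actson X$ with itself.

\begin{lemma}\label{L:recurrent}
The coupling $\Sigma$ is recurrent.
\end{lemma}

\begin{proof}
If not, there are a nonzero projection $q\in L^{\infty}(\Sigma)$ and a finite $F\subseteq\Gamma$ with $qu_{g}q=0$ for $g\notin F$. Here $M$ acts on the left of $\mathcal K=L^{2}(M)\otimes_{D}L^{2}(M)$. By normality,
\begin{equation}\label{E:finite}
qaq=\sum_{g\in F}q\,\EE_{A}(au_{g}^{*})u_{g}\,q\quad\mbox{for all $a\in M$.}
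\end{equation}
Take a nonzero $\xi\in q\mathcal K$, and $v\in\mathcal G$ so that $\xi$ is not orthogonal to $v\otimes L^{2}(M)$. The formula
\[U(d)(x\otimes y)=vdv^{*}xd^{*}\otimes y\]
defines a representation of the unitary group of $D$ which fixes $v\otimes L^{2}(M)$ pointwise. As $1\otimes d^{*}$ commutes with $q$ and with $M$, we have $|\ip{U(d)\xi,\xi}|\leq\|qvdv^{*}q\xi\|\|\xi\|$. By (\ref{E:Popa}) and (\ref{E:finite}), $\ip{U(d_{k})\xi,U(d)\xi}\to0$ for every $d$. Thus $U(d_{k})\xi\to0$ weakly. This forces $\xi$ to be orthogonal to all fixed vectors, a contradiction.
\end{proof}

We now compare measures with their relatively independent versions over a factor.

\begin{definition}
Let $Z$ be a factor of $X$ and $T$ a standard Borel space. Let $\beta$ be a finite measure on $X\times T$ whose first marginal is absolutely continuous with respect to $\mu$. Let $\overline{\beta}$ be its image on $Z\times T$, and set
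\[\beta_{Z}=\int\mu_{z}\otimes\delta_{t}\,d\overline{\beta}(z,t).\]
Thus $\beta_{Z}(f\otimes c)=\beta(\EE_{Z}(f)\otimes c)$. We say that $\beta$ is \emph{absolutely continuous over $Z$} if $\beta\ll\beta_{Z}$, and \emph{singular over $Z$} if $\beta\perp\beta_{Z}$.
\end{definition}

The map $\beta\mapsto\beta_{Z}$ preserves the relation $\ll$, and commutes with $\Gamma$ and with Borel automorphisms of $T$. If two equivalent measures are fixed by this map, then their Radon--Nikodym derivative is a function on $Z\times T$.

Suppose that $\beta\ll\beta'$ and $\beta'=\beta'_{Z}$. Then $\beta$ is absolutely continuous over every factor $W\supseteq Z$. Indeed $\beta'=\beta'_{W}$, so $d\beta_{W}/d\beta'$ is the conditional expectation of $d\beta/d\beta'$ onto $W\times T$.

Lastly, \emph{each of $\sigma$ and $\Sigma$ is either absolutely continuous or singular over any given factor}. For the set carrying the singular part is invariant under both groups, and so is null or conull.

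The next lemma is where we use the Koopman representation. Informally, it records where in $\Gamma$ the difference between $\beta$ and $\beta_{Z}$ is located. Let $Z=Z_{n}$. The embedding in Lemma \ref{L:tower} (i) is $L^{\infty}(Z)$-linear, so it disintegrates into partial isometries
\[V_{z}\colon L^{2}(\mu_{z})\to\ell^{2}(\Gamma,\ell^{2})\]
whose kernels are the constants. For almost every $z$ they satisfy
\begin{equation}\label{E:equivariant}
V_{gz}(\xi\circ g^{-1})(h)=(V_{z}\xi)(g^{-1}h)\quad\mbox{for all $g,h\in\Gamma$.}
\end{equation}

\begin{lemma}\label{L:position}
Let $Z=Z_{n}$. To every finite measure $\beta$ on $X\times T$ which is absolutely continuous over $Z$, one can assign a measure $\widehat{\beta}$ on $Z\times T\times\Gamma$ with the following properties.

(i): The assignment commutes with Borel automorphisms of $T$, and with $\Gamma$, which acts diagonally on $Z\times\Gamma$.

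(ii): $\widehat{r\beta}=r\widehat{\beta}$ for every $\overline{\beta}$-integrable function $r\geq0$ on $Z\times T$.

(iii): $\|\widehat{\beta}_{1}-\widehat{\beta}_{2}\|\leq(\|\beta_{1}\|^{1/2}+\|\beta_{2}\|^{1/2})\|\beta_{1}-\beta_{2}\|^{1/2}$.

(iv): The marginal of $\widehat{\beta}$ on $Z\times T$ is at most $\overline{\beta}$. If $\beta$ is a probability measure, then for every Borel set $R\subseteq X\times T$,
\[1-\|\widehat{\beta}\|\leq\beta(R^{c})^{1/2}+\beta_{Z}(R)^{1/2}.\]
\end{lemma}

\begin{proof}
Choose $\beta'=\beta'_{Z}$ with $\beta\ll\beta'$. Let $\xi=(d\beta/d\beta')^{1/2}$, and regard $\xi_{z,t}=\xi(\cdot,t)$ as an element of $L^{2}(\mu_{z})$. Define
\[\widehat{\beta}(E\times\{g\})=\int_{E}\|(V_{z}\xi_{z,t})(g)\|^{2}\,d\overline{\beta'}(z,t).\]
Enlarging $\beta'$ multiplies $\xi$ by a function of $(z,t)$, so $\widehat{\beta}$ does not depend on $\beta'$. Now (ii) is clear and (i) follows from (\ref{E:equivariant}).

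For (iii), use a common $\beta'$. By the Cauchy--Schwarz inequality, $\|\widehat{\beta}_{1}-\widehat{\beta}_{2}\|\leq(\|\xi_{1}\|_{2}+\|\xi_{2}\|_{2})\|\xi_{1}-\xi_{2}\|_{2}$. Also $\|\xi_{1}-\xi_{2}\|_{2}^{2}\leq\|\beta_{1}-\beta_{2}\|$.

For (iv), take $\beta'=\beta_{Z}$, so that each $\xi_{z,t}$ is a unit vector. Then $\|V_{z}\xi_{z,t}\|^{2}=1-(\int\xi_{z,t}\,d\mu_{z})^{2}$. This gives the first claim, and shows that $1-\|\widehat{\beta}\|\leq\int\xi\,d\beta_{Z}$. Apply the Cauchy--Schwarz inequality on $R$ and on $R^{c}$.
\end{proof}

\begin{proposition}\label{P:amenable}
If $\eta$ is singular over every $Z_{n}$, then $\Gamma\actson(X\times T,\eta)$ is amenable.
\end{proposition}

\begin{proof}
Take increasing finite partitions $P_{n}$ which generate the Borel sets of $T$, and let $\eta_{n}$ be the image of $\eta$ on $X\times P_{n}$. This measure is absolutely continuous with respect to the product of $\mu$ and counting measure, so it is absolutely continuous over $Z_{n}$. Form $\overline{\eta}_{n}$ and $\widehat{\eta}_{n}$ with respect to $Z_{n}$.

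A set which separates $\eta$ from $\eta_{Z_{n}}$ can be approximated by finite unions of rectangles. So by Lemma \ref{L:position} (iv), we may choose the $P_{n}$ so fine that $\|\widehat{\eta}_{n}\|\to1$. Disintegrate
\[\widehat{\eta}_{n}=\theta_{n}\overline{\eta}_{n}\otimes m_{n},\qquad m_{n}\colon Z_{n}\times P_{n}\to\Prob(\Gamma).\]
Here $0\leq\theta_{n}\leq1$, and $\theta_{n}\to1$ in $\eta$-measure. We regard functions on $Z_{n}\times P_{n}$ as functions on $X\times T$.

Fix $g\in\Gamma$ and let $r=d(g\eta)/d\eta$. Let $r_{n}$ be the conditional expectation of $r$ onto $Z_{n}\times P_{n}$, so that $g\overline{\eta}_{n}=r_{n}\overline{\eta}_{n}$. By martingale convergence,
\[\|g\eta_{n}-r_{n}\eta_{n}\|\leq\|r-r_{n}\|_{L^{1}(\eta)}\to0.\]
Lemma \ref{L:position} (i)--(iii) now give $\|g\widehat{\eta}_{n}-r_{n}\widehat{\eta}_{n}\|\to0$. We have $\int r_{n}(1-\theta_{n})\,d\eta=\int r(1-\theta_{n})\,d\eta\to0$, so the same holds with $\overline{\eta}_{n}\otimes m_{n}$ in place of $\widehat{\eta}_{n}$. That is,
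\[\int\|g\,m_{n}(g^{-1}\omega)-m_{n}(\omega)\|_{1}\,d(g\eta)(\omega)\to0.\]
So the $m_{n}$ are Reiter functions.
\end{proof}

It remains to rule out absolute continuity. Let $\eta'$ be a $\Gamma$-quasi-invariant probability measure on $X\times T$ with the same marginals as $\eta$, and set
\[\mathcal M(\eta')=L^{\infty}(X\times T,\eta')\rtimes\Gamma.\]
This von Neumann algebra is generated by a normal copy of $M$ and a central copy of $C$. We write $a\otimes c$ for the product of $a\in M$ and $c\in C$.

\begin{proposition}\label{P:normal}
Suppose that $\eta\ll\eta'$ and $\eta'=\eta'_{Z_{1}}$. Then for every $m$ and every $\xi\in\mathcal K$, the functional
\[a\otimes c\mapsto\ip{\EE_{W_{m}}(a)\xi c,\xi}\]
extends to a normal positive functional on $\mathcal M(\eta')$.
\end{proposition}

\begin{proof}
Write $W=W_{m}$, let $\overline{\eta}$ be the image of $\eta$ on $W\times T$, and set $\mathcal N=L^{\infty}(W\times T,\overline{\eta})\rtimes\Gamma$. The $C^{*}$-algebra $\mathcal A=M_{W}\otimes_{\min}C$ has a natural homomorphism $\lambda\colon\mathcal A\to\mathcal N$ with weakly dense image. It also has the representation $\pi(a\otimes c)\xi=a\xi c$ on $\mathcal K$.

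Since $\eta'=\eta'_{W}$, integration against the measures $\mu_{w}$ is a $\Gamma$-equivariant normal conditional expectation of $L^{\infty}(\eta')$ onto the functions on $W\times T$. Restrict next to the invariant set which carries $\overline{\eta}$. On crossed products, this gives a normal completely positive map $\mathcal M(\eta')\to\mathcal N$ sending $a\otimes c$ to $\lambda(\EE_{W}(a)\otimes c)$. So it suffices to show that $\pi$ is the composition of $\lambda$ with a normal representation of $\mathcal N$.

Let $q$ be the central projection of $\pi(\mathcal A)''$ onto the part of $\pi$ which is singular with respect to $\lambda$. We must show that $q=0$. Let $v$ be a unitary from the second group. Right multiplication by $v^{*}$ conjugates $\pi$ to $\pi\circ(\id\otimes\Ad v)$, and $\id\otimes\Ad v$ extends to an automorphism of $\mathcal N$. Hence $q$ commutes with the right action of $M$. By Lemma \ref{L:commutant}, $q\in M_{W}'\cap M=\CC$.

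Suppose that $q=1$. Let $b$ be the Gaussian variable given by Lemma \ref{L:tower} (ii). Let $\xi_{0}$ be $1$ or $1\otimes1$, with spectral measure $\eta^{0}\ll\eta\ll\eta_{W}$. For large $L$, the set
\[E=\{(x,t):1\leq b(x)\leq2,\ (d\eta^{0}/d\eta_{W})(x,t)\leq L\}\]
has positive $\eta^{0}$-measure. So $\zeta=L^{-1/2}\chi_{E}\xi_{0}$ has a spectral measure $\eta^{\zeta}$ with
\[\eta^{\zeta}\leq\eta_{W},\qquad\int b\,d\eta^{\zeta}>0.\]

Let $\phi$ be the normal state on $\mathcal N$ which integrates the Fourier coefficient at the identity against $\overline{\eta}$. As $\pi$ and $\lambda$ are singular, Kaplansky's density theorem gives positive contractions $a_{i}\in\mathcal A$ with $\pi(a_{i})\to1$ and $\lambda(a_{i})\to0$ strongly. Fix $\varepsilon>0$. For large $i$, the positive invertible element $H=\varepsilon a_{i}+\varepsilon^{-1}(1-a_{i})$ satisfies
\[\ip{\pi(H)\zeta,\zeta}+\phi(\lambda(H^{-1}))<3\varepsilon.\]
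After a small perturbation in norm, we may assume that $H=\sum_{p\in P}H_{p}\otimes p$. Here $P$ is a finite partition of $1$ into projections of $C$, and each $H_{p}\in M_{W}$ is positive and invertible.

Let $\rho_{p}\in L^{1}(M)$ be the density of $a\mapsto\ip{a\zeta p,\zeta p}$. Let $h_{p}\in L^{\infty}(W)$ be the density of $f\mapsto\eta_{W}(f\otimes p)$. Then $\EE_{A}(\rho_{p})\leq h_{p}\leq1$, and $\phi(\lambda(a\otimes p))=\tau(h_{p}a)$ for $a\in M_{W}$. By Theorem \ref{T:compression},
\[\int b\,d\eta^{\zeta}=\sum_{p}\int b\,\EE_{A}(\rho_{p})\,d\mu\leq\frac32\sum_{p}\left(\tau(\rho_{p}H_{p})+\tau(h_{p}H_{p}^{-1})\right)<\frac{9\varepsilon}{2}.\]
Letting $\varepsilon\to0$ gives a contradiction.
\end{proof}

In the next two proofs we use the unit vectors $e_{m}=1\otimes1\in L^{2}(M)\otimes_{M_{W_{m}}}L^{2}(M)$. For $a,a'\in M$ they satisfy
\begin{equation}\label{E:central}
\ip{ae_{m}a',e_{m}}=\tau(\EE_{W_{m}}(a)a'),\qquad\|ae_{m}-e_{m}a\|^{2}=2\|a-\EE_{W_{m}}(a)\|_{2}^{2}\to0.
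\end{equation}

\begin{proposition}\label{P:sigma}
The measure $\sigma$ is singular over every $Z_{n}$.
\end{proposition}

\begin{proof}
If not, we may assume that $\sigma\ll\sigma'$, where $\sigma'=\sigma_{Z_{1}}$. Let $\mathcal M=\mathcal M(\sigma')$. By Proposition \ref{P:normal}, there are normal states $\psi_{m}$ on $\mathcal M$ with
\[\psi_{m}(a\otimes d)=\tau(\EE_{W_{m}}(a)d)=\ip{ae_{m}d,e_{m}}.\]

We use the standard form of $\mathcal M$ (see \cite{Haagerup}). Let $\kappa$ be the Koopman representation of the nonsingular action $\Gamma\times\mathcal G\actson(X\times Y,\sigma')$. The standard Hilbert space is $L^{2}(\sigma')\otimes\ell^{2}(\Gamma)$. Functions act on the first leg, and
\[u_{g}(\xi\otimes\delta_{h})=\kappa(g)\xi\otimes\delta_{gh},\qquad J(\xi\otimes\delta_{h})=\kappa(h^{-1})\overline{\xi}\otimes\delta_{h^{-1}}.\]
For $v\in\mathcal G$, the unitary $U_{v}=\kappa(v)\otimes1$ is the canonical implementation of the automorphism $a\otimes d\mapsto a\otimes vdv^{*}$. It commutes with $M$ and with $J$. So $vJvJU_{v}$ is the canonical implementation of the automorphism $\alpha_{v}(a\otimes d)=vav^{*}\otimes vdv^{*}$.

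We have $\psi_{m}(\alpha_{v}(a\otimes d))=\ip{a(v^{*}e_{m}v)d,v^{*}e_{m}v}$. By (\ref{E:central}) and Kaplansky's density theorem, $\|\psi_{m}\circ\alpha_{v}-\psi_{m}\|\to0$. Let $\xi_{m}$ be the vector in the positive cone which represents $\psi_{m}$. Since $\psi_{m}|_{M}=\tau$, and by the Powers--St\o rmer inequality,
\begin{equation}\label{E:xi}
\|a\xi_{m}\|=\|JaJ\xi_{m}\|=\|a\|_{2}\ \mbox{ for $a\in M$},\qquad\|vJvJU_{v}\xi_{m}-\xi_{m}\|\to0\ \mbox{ for $v\in\mathcal G$}.
\end{equation}

For each $n$ we have $\sigma'=\sigma'_{Z_{n}}$, so $L^{2}(\sigma')$ is the direct integral of the spaces $L^{2}(\mu_{z})$ over $(z,y)\in Z_{n}\times Y$. For $f\in\ell^{\infty}(\Gamma)$, set
\[\Phi_{n}(f)=\left(\int^{\oplus}V_{z}^{*}fV_{z}\right)\otimes1.\]
The map $\Phi_{n}$ is positive. We have $\Phi_{n}(1)=1-Q_{n}$, where $Q_{n}$ is the projection onto $L^{2}(Z_{n}\times Y)\otimes\ell^{2}(\Gamma)$. By (\ref{E:equivariant}), $u_{g}^{*}\Phi_{n}(f)u_{g}=\Phi_{n}(f\circ g)$, where $(f\circ g)(h)=f(gh)$. Moreover $\Phi_{n}(f)$ commutes with every $U_{v}$. It also commutes with $L^{\infty}(Z_{n}\times Y)\overline{\otimes}B(\ell^{2}(\Gamma))$, which contains $JM_{Z_{n}}J$.

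We claim that
\begin{equation}\label{E:gap}
\lim_{n\to\infty}\sup_{m\geq n}\|(1-Q_{n})\xi_{m}\|=0.
\end{equation}
Suppose instead that these norms are bounded below along a sequence of pairs $m\geq n\to\infty$. Taking an ultralimit along this sequence gives a nonzero positive functional
\[\varphi(f)=\lim\ip{\Phi_{n}(f)\xi_{m},\xi_{m}}\]
on $\ell^{\infty}(\Gamma)$. Fix $g\in\Gamma$ and $\varepsilon>0$. Choose a finite linear combination of elements of $\mathcal G$ with $\|u_{g}-\sum_{v}a_{v}v\|_{2}<\varepsilon$, and set
\[R_{n}=\sum_{v}a_{v}U_{v}^{*}J\EE_{Z_{n}}(v)^{*}J.\]
This operator commutes with $M$ and with $\Phi_{n}(f)$. Its adjoint is given by the same formula applied to $\sum_{v}\overline{a_{v}}v^{*}$. By (\ref{E:xi}), we eventually have $\|u_{g}\xi_{m}-R_{n}\xi_{m}\|<\varepsilon$ and $\|u_{g}^{*}\xi_{m}-R_{n}^{*}\xi_{m}\|<\varepsilon$. Since
\[\ip{\Phi_{n}(f)R_{n}\xi_{m},u_{g}\xi_{m}}=\ip{\Phi_{n}(f)\xi_{m},u_{g}R_{n}^{*}\xi_{m}},\]
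we get $|\varphi(f\circ g)-\varphi(f)|\leq2\varepsilon\|f\|_{\infty}$. Thus $\varphi$ is a multiple of an invariant mean. This contradicts nonamenability, and proves (\ref{E:gap}).

Fix $n$ so that $\|(1-Q_{n})\xi_{m}\|\leq1/8$ for all $m\geq n$. For a unitary $d\in D$, the element $x=(d-\EE_{Z_{n}}(d))\otimes d^{*}$ has $\|x\|\leq2$ and $Q_{n}xQ_{n}=0$. Therefore
\[\|\EE_{W_{m}}(d)\|_{2}^{2}-\|\EE_{Z_{n}}(d)\|_{2}^{2}=\psi_{m}(x)\leq1/2.\]
Letting $m\to\infty$, we find that
\[\psi_{n}(d\otimes d^{*})=\|\EE_{W_{n}}(d)\|_{2}^{2}\geq\|\EE_{Z_{n}}(d)\|_{2}^{2}\geq1/2.\]
On the other hand, the Fourier coefficients $\EE_{A}(d_{k}u_{g}^{*})\otimes d_{k}^{*}$ of $d_{k}\otimes d_{k}^{*}$ tend to zero in $L^{2}(\sigma')$, by (\ref{E:Popa}). So $d_{k}\otimes d_{k}^{*}\to0$ weakly in $\mathcal M$. This contradicts the normality of $\psi_{n}$.
\end{proof}

\begin{proposition}\label{P:Sigma}
The measure $\Sigma$ is singular over every $Z_{n}$.
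\end{proposition}

\begin{proof}
If not, we may assume that $\Sigma$ is absolutely continuous over $Z_{1}$. We will approximate $\sigma$ by measures which are absolutely continuous over $Z_{1}$, and use these to build an invariant mean.

Let $\iota_{m}$ be the spectral measure of $e_{m}$ on $Y\times Y$. Its marginals are $\nu$. By (\ref{E:central}),
\begin{equation}\label{E:iota}
\|(v,v)\iota_{m}-\iota_{m}\|\to0\ \mbox{ for $v\in\mathcal G$},\qquad\iota_{m}(F\times F^{c})\to0\ \mbox{ for Borel $F\subseteq Y$}.
\end{equation}
Form the relatively independent joining $\sigma\times_{Y}\iota_{m}$, which is a measure on triples $(x,y,y')$. Let $\sigma_{m}$ be the distribution of $(x,y')$. Then
\begin{equation}\label{E:converge}
\sigma_{m}(f\otimes d)=\sigma(f\otimes\EE_{D}\EE_{W_{m}}(d))\to\sigma(f\otimes d)\quad\mbox{for $f\in A$, $d\in D$.}
\end{equation}

\emph{Step 1: each $\sigma_{m}$ is absolutely continuous over $Z_{1}$.} Define $\Sigma'(f\otimes f')=\Sigma(\EE_{Z_{1}}(f)\otimes\EE_{Z_{1}}(f'))$. Since $\Sigma$ is symmetric, we may apply our assumption in each variable in turn, and we get $\Sigma\ll\Sigma'$.

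In $\mathcal M(\Sigma')$, consider $D\subseteq M$ and the central copy of $A$. These commute. Their joint spectral measure for the faithful normal state defined by $\Sigma'$ is
\[\beta(f\otimes d)=\Sigma'(\EE_{A}(d)\otimes f),\]
and $\beta=\beta_{Z_{1}}$. Their joint spectral measure for any other normal state is absolutely continuous with respect to $\beta$. By Proposition \ref{P:normal} with $\xi=1\otimes1$, this applies to the measure
\[f\otimes d\mapsto\tau(f\,\EE_{D}\EE_{W_{m}}(d)).\]
Finally, $\sigma_{m}$ is a countable convex combination of $\Gamma$-translates of this measure.

\emph{Step 2: the Radon--Nikodym derivatives converge.} Let $\mathcal S$ be the span of the functions $\chi_{E\times F}$, where $E$ belongs to some $Z_{n}$ and $F\subseteq Y$ is Borel. This algebra is $\Gamma\times\mathcal G$-invariant and dense in $L^{1}(\sigma)$. We claim that
\begin{equation}\label{E:RN}
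\limsup_{m\to\infty}\|s\sigma_{m}-r\sigma_{m}\|\leq\|s\sigma-r\sigma\|\quad\mbox{for $s=(g,v)\in\Gamma\times\mathcal G$, $r\in\mathcal S$.}
\end{equation}
Indeed, $s\sigma_{m}$ is a marginal of $s\sigma\times_{Y}(v,v)\iota_{m}$. Since $s\sigma$ has second marginal $\nu$, the latter measure is within $\|(v,v)\iota_{m}-\iota_{m}\|$ of $s\sigma\times_{Y}\iota_{m}$. That in turn is within $\|s\sigma-r\sigma\|$ of $r(x,y)(\sigma\times_{Y}\iota_{m})$. By (\ref{E:iota}), replacing $r(x,y)$ by $r(x,y')$ causes an error which tends to zero. This proves (\ref{E:RN}).

\emph{Step 3: an invariant mean.} By Proposition \ref{P:sigma}, for every $n$ there is a finite union of rectangles $R$ with $\sigma(R^{c})<1/n$ and $\sigma_{Z_{n}}(R)<1/n$. By (\ref{E:converge}), both inequalities hold for $\beta_{n}=\sigma_{m(n)}$ if $m(n)\geq n$ is large enough. By Step 1 we may form $\widehat{\beta}_{n}$ with respect to $Z_{n}$, and $\|\widehat{\beta}_{n}\|\to1$ by Lemma \ref{L:position} (iv).

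Fix a free ultrafilter. For $r\in\mathcal S$ and $f\in\ell^{\infty}(\Gamma)$, the ultralimit of $\widehat{\beta}_{n}(r\otimes f)$ has absolute value at most $\|r\|_{L^{1}(\sigma)}\|f\|_{\infty}$, and it equals $\sigma(r)$ if $f=1$. So there is a positive unital map $\Phi\colon\ell^{\infty}(\Gamma)\to L^{\infty}(\sigma)$ with
\[\int r\,\Phi(f)\,d\sigma=\lim\widehat{\beta}_{n}(r\otimes f).\]
Given $s=(g,v)$ and $0<\varepsilon<1$, choose $r\geq0$ in $\mathcal S$ with $\|s\sigma-r\sigma\|<\varepsilon$. By (\ref{E:RN}) and Lemma \ref{L:position}, $\limsup_{n}\|s\widehat{\beta}_{n}-r\widehat{\beta}_{n}\|\leq3\sqrt{\varepsilon}$. Evaluate on $r'\otimes f$ with $r'\in\mathcal S$, and let $\varepsilon\to0$. We obtain
\[\int(r'\circ s)\,\Phi(f\circ g)\,d\sigma=\int r'\,\Phi(f)\,d(s\sigma),\]
and so $\Phi(f\circ g)=\Phi(f)\circ s$. Taking $g=e$ shows that $\Phi$ has values in $L^{\infty}(\sigma)^{\mathcal G}=A$. Taking $v=1$ then shows that $f\mapsto\int\Phi(f)\,d\mu$ is an invariant mean on $\Gamma$, a contradiction.
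\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
(ii): By Propositions \ref{P:Sigma} and \ref{P:amenable}, the first copy of $\Gamma$ acts amenably on $(X\times X,\Sigma)$. By symmetry, so does the second. Thus $\Sigma$ is an amenable coupling, and it is recurrent by Lemma \ref{L:recurrent}.

(i): Write $M=D\rtimes\Lambda$ with $D=L^{\infty}(Y)$. If $D$ is unitarily conjugate to $A$, then the actions are orbit equivalent and we are done. Otherwise the results of this section apply. We take $\mathcal G$ to be generated by $\Lambda$ and countably many unitaries of $D$. Then $\sigma$ is a coupling of the two actions, and $\Gamma$ acts amenably on it by Propositions \ref{P:sigma} and \ref{P:amenable}. We must show that $\Lambda$ does too.

Let $\mathcal L$ be the von Neumann algebra generated by the left action of $M$ and the right action of $A$ on $L^{2}(M)\otimes_{D}L^{2}(M)$. Its commutant consists of the elements of $L^{\infty}(\Sigma)'$ which commute with every $u_{g}$. Let $m_{n}$ be Reiter functions for $\Gamma\actson(X\times X,\Sigma)$. A pointwise weak$^{*}$ cluster point of the maps
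\[S\mapsto\sum_{g\in\Gamma}m_{n}(\cdot)(g)\,u_{g}Su_{g}^{*}\]
is a conditional expectation from the type I algebra $L^{\infty}(\Sigma)'$ onto $\mathcal L'$. So $\mathcal L'$ is injective, and hence so is $\mathcal L$.

Now write
\[L^{2}(M)\otimes_{D}L^{2}(M)=\bigoplus_{v\in\Lambda}v\otimes L^{2}(M).\]
The group $\Lambda$ permutes the summands. On the summand indexed by $v$, an element $d\in D$ acts as left multiplication by $v^{*}dv$, and $A$ acts by right multiplication. The left action of $D$ and the right action of $A$ on $L^{2}(M)$ generate a copy of $L^{\infty}(\sigma)$, as one sees by taking adjoints in $L^{2}(M)$. So this is the regular representation of a crossed product, and $\mathcal L\cong L^{\infty}(\sigma)\rtimes\Lambda$. The action of $\Lambda$ on $(X\times Y,\sigma)$ is free, since it is free on $Y$. A free action with injective crossed product is amenable \cite[Chapter 6]{ADR}.
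\end{proof}

\section{Bounded Cohomology and Uniqueness of Cartan Subalgebras}

Recall that if $\Gamma$ acts isometrically on a Banach space $E$, then $H_{b}^{*}(\Gamma,E)$ is the cohomology of the complex of bounded equivariant maps $\Gamma^{*+1}\to E$. The following is a version of the standard double complex argument for amenable actions (see \cite{Monod}, and \cite{MS} for its use in orbit equivalence).

\begin{proposition}\label{P:double}
Let $\eta$ be an amenable coupling of $\Gamma\actson(X,\mu)$ and $\Lambda\actson(Y,\nu)$. Let $\mathcal H$ be a separable unitary representation of $\Gamma$, on which $\Lambda$ acts trivially. Then for all $n$,
\[H^{n}_{b}(\Gamma,L^{\infty}(X,\mathcal H))\cong H^{n}_{b}(\Lambda,L^{\infty}(\eta,\mathcal H)^{\Gamma}).\]
\end{proposition}

\begin{proof}
For $p,q\geq-1$, let $K^{p,q}$ be the space of bounded $\Gamma\times\Lambda$-equivariant maps
\[\Gamma^{p+1}\times\Lambda^{q+1}\to L^{\infty}(\eta,\mathcal H).\]
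With the homogeneous differentials, this is a double complex.

Fix $q\geq0$. Setting the first $\Lambda$-variable equal to $e$ identifies $K^{p,q}$ with the bounded $\Gamma$-equivariant maps on $\Gamma^{p+1}\times\Lambda^{q}$. Let $m_{k}$ be Reiter functions for $\Gamma$. Taking weak$^{*}$ limits along a fixed ultrafilter, set
\[(IF)(g_{1},\dots,g_{p},\ell)=\lim_{k}\sum_{g\in\Gamma}m_{k}(\cdot)(g)\,F(g,g_{1},\dots,g_{p},\ell).\]
Then $IF$ is bounded and $\Gamma$-equivariant, and $I$ is a contracting homotopy. So the complex $(K^{p,q})_{p\geq-1}$ is exact. In the same way, $(K^{p,q})_{q\geq-1}$ is exact for each $p\geq0$.

Hence the two edge complexes $(K^{p,-1})_{p\geq0}$ and $(K^{-1,q})_{q\geq0}$ have the same cohomology. Since $L^{\infty}(\eta,\mathcal H)^{\Lambda}=L^{\infty}(X,\mathcal H)$, this is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:cohomology}]
Apply Proposition \ref{P:double} with $\mathcal H=\CC$ to the coupling given by Theorem \ref{T:main} (i).
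\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Cartan}]
By Theorem \ref{T:main} (ii), it suffices to show that $\Gamma\actson(X,\mu)$ has no recurrent amenable coupling with any action $\Lambda\actson(Y,\nu)$. Suppose that $\eta$ is one, and set $\Omega=X\times Y$.

(a): Suppose that $F\in L^{\infty}(\eta,\mathcal H)^{\Gamma}$ is nonzero. Choose $\xi\ne0$ so that $E=\{\omega:\|F(\omega)-\xi\|<\|\xi\|/4\}$ has positive measure. Whenever $\eta(gE\cap E)>0$, we have $\|g\xi-\xi\|<\|\xi\|/2$. By recurrence this happens for infinitely many $g$, which contradicts mixing. So $L^{\infty}(\eta,\mathcal H)^{\Gamma}=0$.

By Proposition \ref{P:double}, $H^{n}_{b}(\Gamma,L^{\infty}(X,\mathcal H))=0$ for all $n$. Integration over $X$ exhibits $\mathcal H$ as a direct summand of $L^{\infty}(X,\mathcal H)$. So $H_{b}^{n}(\Gamma,\mathcal H)=0$ for all $n$, contrary to hypothesis.

(b): Let $G$ be the Lie group and $P$ a minimal parabolic subgroup. We use the following classical facts (see \cite[Section 3.2]{Zimmer} and \cite{Furstenberg}).
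\begin{itemize}
\item If $G$ acts on a real projective space through a linear representation, then its orbits on the space of probability measures are locally closed, and the stabilizers are real algebraic.
\item A $G$-invariant probability measure on such a projective space is supported on the fixed points.
\item The stabilizer of a probability measure on $G/P$ is amenable.
\end{itemize}

By amenability there is a $\Gamma$-equivariant measurable map $\phi\colon\Omega\to\Prob(G/P)$. Enumerate $\Lambda$ as $v_{1},v_{2},\dots$, and let $H_{k}(\omega)$ be the stabilizer of
\[\phi_{k}(\omega)=\phi(v_{1}\omega)\otimes\cdots\otimes\phi(v_{k}\omega)\in\Prob((G/P)^{k}).\]
These are decreasing amenable algebraic groups. Their Lie algebras are eventually equal to some $\mathfrak h(\omega)$, which is the intersection of the Lie algebras of the stabilizers of all $\phi(v\omega)$, $v\in\Lambda$.

The map $\mathfrak h$ is $\Lambda$-invariant, so it is a function on $X$. It is also $\Gamma$-equivariant. So $\mathfrak h_{*}\mu$ is a $\Gamma$-invariant probability measure on a Grassmannian of the Lie algebra of $G$. By Zariski density it is $G$-invariant, and thus $\mathfrak h(\omega)$ is almost surely an ideal. Since the $H_{k}(\omega)$ are amenable and $G$ has no compact factors, $\mathfrak h(\omega)=0$. Hence there is a $k$ for which $H_{k}(\omega)$ is finite on a set of positive measure.

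The $G$-orbits in $\Prob((G/P)^{k})$ are locally closed, so they have a Borel transversal $B$. For a compact $K\subseteq G$, let $B_{K}$ be the set of points of $B$ whose stabilizer lies in $K$. If $K$ is large, then $E=\phi_{k}^{-1}(KB_{K})$ has positive measure. If $\eta(gE\cap E)>0$, then $g\in KKK^{-1}$. As $\Gamma$ is discrete, there are only finitely many such $g$. This contradicts recurrence.
\end{proof}

The case which our method leaves open is that of a second Cartan subalgebra whose coupling with $L^{\infty}(X)$ is singular over every $Z_{n}$. For Bernoulli shifts, \cite{Zhao} excludes singular couplings by estimates which use independence of the coordinates. We do not know a substitute which uses only entropy. We have also used factors which approximate $X$ and over which $X$ still has positive entropy, and finite positive entropy does not by itself appear to supply these.

\begin{question}\label{Q}
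Let $\Gamma\actson(X,\mu)$ be a free ergodic action of a nonamenable group with positive Rokhlin entropy. Is $L^{\infty}(X)$ the unique Cartan subalgebra of $L^{\infty}(X)\rtimes\Gamma$ up to unitary conjugacy? Is this true at least when the entropy is infinite?
\end{question}

\appendix

\section{A Weighted Compression Inequality}

We prove the inequality used in Proposition \ref{P:normal}. It plays the role of \cite[Theorem 4.1]{Zhao}, which concerns the weight $h=1$. We need arbitrary weights because the densities $h_{p}$ may concentrate on very small sets. As in \cite{Zhao}, we reveal $b$ through small independent signs. The quantity we follow along the way is the variational expression for fidelity \cite{Alberti}. Adding the diagonal of a resolvent as a drift, so that the resolvent becomes a martingale, is a device familiar from the theory of random operators (compare \cite{SZ}).

\begin{theorem}\label{T:compression}
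Let $\Gamma\actson(X,\mu)$ be a probability measure-preserving action, $A=L^{\infty}(X)$ and $M=A\rtimes\Gamma$. Let $W$ be a factor. Let $b$ be a standard Gaussian random variable on $X$ whose translates are independent, and jointly independent of $W$. Suppose that $\rho\in L^{1}(M)$ and $h\in L^{\infty}(W)$ are positive, and that $\EE_{A}(\rho)\leq h$. Then for every positive invertible $H\in M_{W}$,
\[\int b\,\EE_{A}(\rho)\,d\mu\leq\frac32\left(\tau(\rho H)+\tau(hH^{-1})\right).\]
\end{theorem}

\begin{proof}
We may replace $\rho,h$ by $\min(\rho,j)+1/j$ and $h+1/j$, and then let $j\to\infty$. So assume that $\rho$ and $h$ are bounded and invertible.

For a von Neumann algebra $M_{W}\subseteq Q\subseteq M$, set
\[F(Q)=\inf\{\tau(\rho K)+\tau(hK^{-1}):K\in Q\mbox{ positive and invertible}\}.\]
The infimum is attained. To see this, let $r=\EE_{Q}(\rho)$ and $H_{Q}=r^{-1/2}(r^{1/2}hr^{1/2})^{1/2}r^{-1/2}$, so that $H_{Q}rH_{Q}=h$. Then
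\[\tau(\rho K)+\tau(hK^{-1})-2\tau(rH_{Q})=\|r^{1/2}K^{1/2}-r^{1/2}H_{Q}K^{-1/2}\|_{2}^{2}.\]
So $H_{Q}$ is a minimizer, and $F(Q)=2\tau(hH_{Q}^{-1})$. Also $h\leq\|\rho\|H_{Q}^{2}$. Hence $\|H_{Q}^{-1}\|^{2}\leq\|\rho\|\|h^{-1}\|$, a bound which does not depend on $Q$.

Fix a large $n$ and put $s=n^{-1/2}$. Divide $\RR$ into $2^{n}$ intervals of equal Gaussian measure. Label them from left to right by the elements of $\{\pm1\}^{n}$, in nondecreasing order of their coordinate sums. Let $(\epsilon_{1},\dots,\epsilon_{n})$ be the label of the interval containing $b$. The translates of all the $\epsilon_{k}$ are independent fair signs, and are jointly independent of $W$. By the central limit theorem, $s\sum_{k}\epsilon_{k}\to b$ almost everywhere as $n\to\infty$. These sums are bounded in $L^{2}$, so they also converge in $L^{1}$.

Let $Q_{k}$ be generated by $M_{W}$ and $\epsilon_{1},\dots,\epsilon_{k}$, and let $F_{k}=F(Q_{k})$. Thus $F_{0}\geq F_{1}\geq\dots\geq F_{n}\geq0$. Fix $k<n$ and write
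\[\epsilon=\epsilon_{k+1},\qquad G=H_{Q_{k}}^{-1},\qquad w=\EE_{A}(G)\in Q_{k}.\]
By independence and the Fourier expansion of $G$,
\[\EE_{Q_{k}}(\epsilon)=0,\qquad\EE_{Q_{k}}(\epsilon G\epsilon)=w.\]
Consider $K=H_{Q_{k}}-s\epsilon+s^{2}w\in Q_{k+1}$. For large $n$ it is positive and invertible, and
\[K^{-1}=G+sG\epsilon G-s^{2}GwG+s^{2}G\epsilon G\epsilon G+O(s^{3}).\]
The error is in operator norm, with a constant which depends only on $\|\rho\|\|h^{-1}\|$. The two second order terms cancel under $\EE_{Q_{k}}$, so $\EE_{Q_{k}}(K^{-1})=G+O(s^{3})$. Using $K$ in the definition of $F_{k+1}$, we get
\[F_{k+1}\leq F_{k}-s\tau(\rho\epsilon)+s^{2}\tau(\rho w)+O(s^{3}).\]
Since $w$ is a positive element of $A$, the hypothesis gives
\[\tau(\rho w)\leq\tau(hw)=\tau(hG)=F_{k}/2\leq F_{0}/2.\]
Summing over $k$,
\[\int\Big(s\sum_{k=1}^{n}\epsilon_{k}\Big)\EE_{A}(\rho)\,d\mu\leq\frac32F_{0}+O(n^{-1/2}).\]
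Letting $n\to\infty$ completes the proof.
\end{proof}

\end{document}
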